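# Three-braids, Alexander's theorem, and contact 3-manifolds in the standard 5-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed connected contact 3-manifold with $c_1=0$ embeds in the standard contact 5-sphere as a simple braid of degree three, in infinitely many isotopy classes. Both the hypothesis and the degree are optimal. We also prove a smooth Alexander braiding theorem in all dimensions. In particular, every embedding of a closed oriented 3-manifold in $S^5$ is isotopic to a braided contact embedding. Finally, every Stein domain of complex dimension two with $c_1=0$ is deformation equivalent to the intersection of an algebraic surface with the unit ball of $\mathbb C^3$.

## 1. Introduction

Contact structures are positive and cooriented. Identify the complement of a standard circle in $S^{n+2}$ with $S^n\times\mathbb R^2$.

Let $M^n$ be closed and oriented. An embedding $M\to S^n\times\mathbb R^2$ is a *braid* if its projection $p\colon M\to S^n$ is a branched covering. We call $p$ *simply ramified* if it is an orientation-preserving local diffeomorphism outside a closed codimension-two submanifold $\mathcal R$, along which it has the local form $(a,w)\mapsto(a,w^2)$, $w\in\mathbb C$. If moreover $p|_{\mathcal R}$ is an embedding, the braid is *simple*.

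### Previous results

*Contact embeddings.* Kasuya [Kas] showed that a contact 3-manifold in $(S^5,\xi_{std})$ has $c_1=0$. Etnyre and Furukawa [EF] used braids to prove the converse for $S^3$, $S^1\times S^2$, $T^3$ and certain lens spaces, and for overtwisted structures when $H_1$ has no 2-torsion. After work of Pancholi–Pandit [PP] and Honda–Huang [HH], Casals, Pancholi and Presas [CPP] proved an existence $h$-principle that gives the converse in general. It does not produce braids or embeddings compatible with open books.

*Braids and open books.* Hilden, Lozano and Montesinos [HLM] realized every closed oriented 3-manifold as a smooth 3-braid. This gives *some* braided contact structure on each manifold [EF]. Embeddings into the trivial open book of $S^5$ were constructed for restricted monodromies in [EL, Sa]. Kute, Pancholi and Pandit [KPP] recently constructed smooth ones for all closed oriented 3-manifolds; an earlier unpublished sketch of Mori is recorded in [EL].

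*Braiding a given embedding.* This is due to Alexander [Al] for $n=1$, and to Viro and Kamada [Kam] for $n=2$. Kolay [Ko] proved it for $n=3$ in the piecewise linear category, where the branch set need not be a manifold. The smooth problem is Question 1.25 of [EF], where a positive answer for $n=3$ is conjectured.

### New results

**Theorem A.** *Let $(M,\xi)$ be a closed connected contact 3-manifold with $c_1(\xi)=0$.*

1. *There is a contact embedding $(M,\xi)\to(S^5,\xi_{std})$ that is a simple braid of degree three, branched along a transverse link. The trivial open book of $S^5$ restricts to an open book supporting $\xi$.*
2. *Such embeddings exist in infinitely many smooth isotopy classes.*

The hypothesis is necessary by [Kas]. The degree cannot be lowered for $T^3$: the involution of a double branched cover $T^3\to S^3$ would act by $-1$ on $H^1(T^3;\mathbb Q)$, and hence would reverse orientation.

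**Theorem B.** *Let $n\ge1$. Every smooth embedding of a closed oriented $n$-manifold in $S^{n+2}$ is smoothly isotopic to a simply ramified braid for which $p|_{\mathcal R}$ is an immersion with normal crossings. For $n\le3$ this braid is simple. For $n=3$ it can also be taken to be a contact submanifold of $(S^5,\xi_{std})$.*

**Theorem C.** *A connected Stein domain $W$ of complex dimension two is deformation equivalent to the intersection of the unit ball in $\mathbb C^3$ with a smooth algebraic surface transverse to $S^5$ if and only if $c_1(W)=0$.*

For comparison, the general embedding theorem puts Stein surfaces in $\mathbb C^4$ [EG]. Rudolph [Ru2] constructed families of transverse intersections of complex surfaces with $S^5$, called transverse $\mathbb C$-links, and raised the problem of characterizing them. Singularities inside the ball can be removed by adding a small constant to the equation. So Theorem C shows that the connected contact manifolds which occur are exactly those having a Stein filling with $c_1=0$.

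Theorem A prescribes the contact structure and Theorem B prescribes the isotopy class. We do not claim to prescribe both at once.

The main input for Theorems A and C is the monodromy theorem of Portilla Cuadrado and Salter [PS], which rests on work of Calderon and Salter. The proof of Theorem B is independent of it.

## 2. A universal family of curves

Let $\Sigma$ be a compact connected oriented surface with one boundary component. A *framing* $\phi$ is a homotopy class of nowhere zero vector fields. Since $H^1(\Sigma,\partial\Sigma)\cong H^1(\Sigma)$, its stabilizer in the mapping class group is the same whether or not homotopies are taken relative to $\partial\Sigma$.

A simple closed curve is *admissible* if it is nonseparating and has winding number zero. Dehn twists about admissible curves preserve $\phi$. The winding number plus one, taken modulo 2 on simple closed curves, defines a quadratic form on $H_1(\Sigma;\mathbb Z/2)$, and hence an Arf invariant. We use two known facts.

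**(F1)** Framed surfaces of the same genus $g\ge2$ and the same Arf invariant are related by an orientation- and framing-preserving diffeomorphism [RW, Kaw].

**(F2)** For $g$ sufficiently large, the stabilizer of a framing has abelianization $\mathbb Z/24$ [RW, Corollary 3.2].

Fix $m\ge7$ prime to 3, and put
$$f(x,y)=y^3-3y+x^m-mx .$$
The critical points of $f$ are nondegenerate. The critical values are $\pm2-(m-1)\omega$ with $\omega^{m-1}=1$. They are nonzero, and they are distinct because $4/(m-1)$ is not an algebraic integer. Let $\Delta$ be the set of critical values.

Let $K$ be so large that $\Delta\subset\{|c|<K\}$. For $|c|\le K$ and $r$ large, put
$$F_c=f^{-1}(c)\cap\{|x|\le r\},\qquad F=F_0 .$$
Near $|x|=r$ the projection to $x$ is an unbranched covering. Keeping $x$ fixed therefore trivializes the boundaries $\partial F_c$ over the whole disc $|c|\le K$.

The surface $F$ has one boundary component and genus $m-1$. It carries the Hamiltonian framing $\phi_F$, given by $(f_y,-f_x)$. We obtain a monodromy representation
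$$\operatorname{mon}\colon\pi_1(\mathbb C\setminus\Delta,0)\to\operatorname{Mod}(F).$$
Changing $r$ only changes a collar.

**(F3)** The image of $\operatorname{mon}$ is the stabilizer of $\phi_F$. The vanishing cycles of $f$, along paths from $0$ to $\Delta$ that need not be embedded, are exactly the admissible curves.

To see this, recall Theorems A and B of [PS]. They apply to an isolated plane curve singularity, not of type $A$ or $D$, whose Milnor fibre has genus at least 5. They state that the geometric monodromy group is the stabilizer of the Hamiltonian framing, and that a nonseparating curve is a vanishing cycle exactly when its winding number is zero.

The singularity $y^3+x^m$ satisfies these hypotheses. For small $s>0$, the function
$$s^{3m}f(s^{-3}x,s^{-m}y)=y^3+x^m-3s^{2m}y-ms^{3m-3}x$$
is a Morsification of it. A Morsification realizes the whole monodromy group of the versal deformation. The vanishing cycles form a single orbit of this group, because the discriminant is irreducible [AGV, §3]. This gives (F3).

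**Lemma 2.1.** *Let $(\Sigma,\phi)$ have genus $g$. Suppose it is the page of an open book whose monodromy preserves $\phi$, or the fibre of a Lefschetz fibration with admissible vanishing cycles. Let $m\ge\max(7,g+3)$ be prime to 3. Then, after positive stabilizations, the same holds with $(\Sigma,\phi)=(F,\phi_F)$.*

*Proof.* For $i=1,2$, let $S_i$ be the genus $i$ neighbourhood of a chain of $2i$ curves. Frame it so that these curves are admissible. Both framings have Arf invariant 1. For $S_2$, use the symplectic basis $c_1,c_2,c_1+c_3,c_4$ modulo 2, on which the quadratic form takes the values $1,1,0,1$.

Taking the boundary sum with $S_i$ and adding the positive twists about its chain is a sequence of positive stabilizations. It preserves the hypothesis.

Add $j$ copies of $S_2$ and $m-1-g-2j$ copies of $S_1$, where $j\in\{0,1\}$. Both choices give genus $m-1$, and they give different Arf invariants. Now apply (F1). ∎

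## 3. Proof of Theorem A

### The open book

By Giroux [Gi], $\xi$ is supported by an open book $(\Sigma,\varphi)$ with connected binding. On the mapping torus, projection along the Reeb field identifies $\xi$ with the tangent bundle of the pages.

Since $c_1(\xi)=0$, this bundle has a nowhere zero section. Its restriction to one page is a framing preserved by $\varphi$. By Lemma 2.1 we may assume that $\Sigma=F$ and that $\varphi$ preserves $\phi_F$.

By (F3) there is a smooth loop $\gamma\colon S^1\to\mathbb C\setminus\Delta$, based at $0$, with monodromy $\varphi$.

### The braid

Choose a smooth function $h\colon\mathbb C\to\mathbb C$ with $h(t)=0$ for $|t|\le\frac14$ and $h(t)=\gamma(\theta)$ for $|t|\ge\frac12$, where $\theta=\arg t$. Write $S^3=\{|t|^2+|w|^2=1\}$. For small $\varepsilon>0$ put $x=w/\varepsilon$, and define
$$N=\{(t,w,y)\in S^3\times\mathbb C:\ y^3-3y+x^m-mx=h(t)\}.$$
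Let $p\colon N\to S^3$ be the projection.

The cubic in $y$ has a multiple root only when
$$x^m-mx\pm2=h(t).\tag{1}$$
This bounds $|x|$ independently of $\varepsilon$. Hence, for small $\varepsilon$, the map $p$ is an unbranched 3-fold covering over the solid torus $\{|t|\le\frac12\}$.

Over the complementary solid torus, $N$ is the surface bundle with fibres $F_{\gamma(\theta)}$, where $r=\sqrt3/(2\varepsilon)$. In particular, $N$ is a closed smooth 3-manifold. Orient it by $p$.

The ramification set is $\mathcal R=\{y=\pm1\}$. There $f_x\ne0$, since $\gamma$ avoids $\Delta$. So $(\theta,y)$ are positive local coordinates, and
$$x=x_0(\theta)+(y\mp1)^2U(\theta,y),$$
with $U$ nonzero and holomorphic in $y$. Thus $p$ is simply ramified. It embeds $\mathcal R$ onto the closed $2m$-strand braid (1), so $N$ is a simple braid of degree three.

The function $\theta$ defines an open book on $N$ with binding $\{t=0\}$. The meridians of the binding are the lifts of the circles $\{|t|=\frac12,\ x=\text{const}\}$. These give exactly the boundary trivialization used in Section 2. So this open book is $(F,\varphi)$.

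### The contact form

For a complex coordinate $z$, write $\alpha_z=\operatorname{Im}(\bar z\,dz)$. The standard contact form on $S^3$ is
$$\alpha=\alpha_t+\alpha_w=(1-\varepsilon^2|x|^2)\,d\theta+\varepsilon^2\alpha_x .$$
In the coordinates $(\theta,x)$, the link (1) does not depend on $\varepsilon$. Fix $\varepsilon$ so small that $\alpha$ is a positive multiple of $d\theta$ along this link.

For $\delta>0$, embed $S^3\times\mathbb C$ in $S^5$ by
$$j_\delta(t,w,y)=(t,w,\delta y)\big/\sqrt{1+\delta^2|y|^2}.$$
This map respects the open books defined by $\arg t$. The standard contact form of $S^5$ pulls back on $N$ to a positive multiple of $\beta=p^*\alpha+\delta^2\alpha_y$. We have
$$\beta\wedge d\beta=p^*(\alpha\wedge d\alpha)+\delta^2\,(p^*\alpha\wedge d\alpha_y+\alpha_y\wedge p^*d\alpha).$$

We argue as in [EF, §4]. The first term is nonnegative, and positive off $\mathcal R$. Along $\mathcal R$ we have $p^*d\alpha=0$, and $p^*\alpha$ is a positive multiple of $d\theta$. So the bracket is positive near $\mathcal R$. By compactness, $\beta$ is a positive contact form for small $\delta$.

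On a page, $d\beta=d\alpha_w+\delta^2d\alpha_y$. Where $|t|\ge\frac12$ or $0<|t|\le\frac14$, the map $(w,y)$ embeds the page as a complex curve, so $d\beta>0$. On the remaining compact part, $w$ is a positive local coordinate, so $d\beta>0$ for small $\delta$. Likewise $\beta>0$ on the binding for small $\delta$.

Thus $\ker\beta$ is supported by $(F,\varphi)$. By [Gi], $(N,\ker\beta)$ is contactomorphic to $(M,\xi)$. This proves part 1.

### Infinitely many isotopy classes

Take $m$ large enough for (F2). Let $E\colon\pi_1(\mathbb C\setminus\Delta)\to\mathbb Z$ be the sum of the winding numbers about the points of $\Delta$. This homomorphism is onto. By (F2) and (F3) it cannot factor through $\operatorname{mon}$. So $E(\gamma)$ takes infinitely many values on loops $\gamma$ with monodromy $\varphi$.

For each such loop, choose $h$ so that $h^{-1}(\Delta)$ is finite. Arrange that near each of its points $t_i$, the function $h-h(t_i)$ equals $t-t_i$ or its conjugate. Let $n_+$ and $n_-$ count the two types. Then $n_+-n_-=E(\gamma)$.

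The equation of $N$ defines a smooth 4-manifold $Z\subset B^4\times\mathbb C$. The formula for $j_\delta$ embeds $Z$ properly in $B^6$ with boundary $j_\delta(N)$.

The part of $Z$ over $|t|\le\frac12$ is an achiral Lefschetz fibration, and the rest of $Z$ is a collar on its vertical boundary. The fibration has $n_+$ positive and $n_-$ negative critical points, and its boundary open book is $(F,\varphi)$. All its vanishing cycles have winding number zero. So the Chern class term vanishes in the formula for Gompf's invariant [DGS, Corollary 3.6], [EO, §3], which reads
$$d_3(\xi)=-\tfrac14\bigl(3\operatorname{sign}(Z)+2\chi(Z)\bigr)+n_- .$$
Since $\chi(Z)=3-2m+n_++n_-$, we obtain
$$3\operatorname{sign}(Z)=4m-6-4d_3(\xi)-2E(\gamma).$$
Thus infinitely many signatures occur.

The signature depends only on the oriented isotopy class of $j_\delta(N)$. Indeed, two such 4-manifolds with isotopic boundaries glue to a closed oriented 4-manifold in $S^6$. That manifold is stably parallelizable, so its signature is zero, and Novikov additivity applies. This proves part 2. ∎

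## 4. Proof of Theorem B

We first make the projection to $S^n$ orientation-preserving outside finitely many standard discs. We then throw each disc over the axis, as in Alexander's argument [Al] and Kolay's cellular moves [Ko]. An explicit model keeps this last step smooth.

Regard the embedding as
$$e=(g,z)\colon M\to\mathbb R^{n+1}\times\mathbb R .$$
The braid axis is $(\{0\}\times\mathbb R)\cup\{\infty\}$. Identify $S^n\times\mathbb R$ with $\mathbb R^{n+1}\setminus\{0\}$ by $(q,s)\mapsto\exp(s)\,q$. Then $p$ is the $S^n$-component of $g$.

### Step 1. An immersed diagram

The normal bundle of a closed oriented codimension-two submanifold of Euclidean space is trivial. The compression theorem [RS] says that, in codimension at least two, a normal vector field can be made parallel to $\partial_z$ by an isotopy. So we may assume that $g$ is an immersion.

By general position, $g$ has normal crossings and misses $0$. Let $Y_k$ be the set of points with exactly $k$ preimages. It is a submanifold of codimension $k$, and $\bigcup_{j\ge k}Y_j$ is compact.

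Coorient the sheets of $g$ by conormals $\nu$, with the following convention: $\nu(\partial_s)>0$ exactly where $p$ is an orientation-preserving local diffeomorphism.

### Step 2. Isolating the bad points

Call a point of $S^n\times\mathbb R$ *good* if some tangent vector $X$ satisfies $ds(X)>0$ and $\nu_i(X)>0$ for all sheets through that point. Otherwise call it *bad*.

The good points form an open set. A compact set of good points stays good under $C^1$-small changes of $s$. Since the $\nu_i$ are linearly independent, a point of $Y_k$ is bad exactly when
$$-ds=c_1\nu_1+\dots+c_k\nu_k\qquad\text{with all }c_i\ge0.\tag{2}$$
In particular, a bad point is a critical point of $s|_{Y_k}$.

We remove the bad points of $Y_k$, for $k\ge2$, by downward induction on $k$. Suppose that $\bigcup_{j>k}Y_j$ consists of good points. After a small generic translation of $g$, this remains true and $s|_{Y_k}$ is a Morse function. The bad points of $Y_k$ then form a compact discrete set, so there are finitely many.

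At such a point, number the sheets so that $c_1>0$. Choose centred coordinates in which the sheets are $\{x_i=0\}$, $i\le k$. Apply an isotopy, supported in a small ball, that rotates the $(x_1,x_2)$-plane by an angle depending on $|x|$ and equal to $\pi$ near the centre.

This isotopy fixes $Y_k$ pointwise, so it creates no critical points of $s|_{Y_k}$. At the centre it replaces $\nu_1,\nu_2$ by their negatives, so (2) now fails there. New bad points can appear only in $Y_j$ with $j<k$. This completes the induction.

After one more generic translation, there are finitely many bad points. They lie in $Y_1$ and are nondegenerate critical points of $s|_{Y_1}$. A small perturbation near each of them makes their $s$-values distinct.

### Step 3. Straightening

Consider a bad point at level $s_0$. By the Morse lemma, there are local coordinates $x=(u,v)\in\mathbb R^k\times\mathbb R^l$ on $S^n$, with $k+l=n$, in which the sheet is the graph $\sigma=Q(x)$. Here
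$$\sigma=(s-s_0)/\kappa^2,\qquad Q=|v|^2-|u|^2,\qquad\text{and we write }\rho=|u|^2+|v|^2.$$
By rescaling $x$, we can take $\kappa>0$ as small as we like. So we may assume that the region $\{|x|\le2,\ |\sigma|\le1\}$ lies in the chart and meets no other sheet. We may also assume that these regions, for different bad points, have disjoint $s$-intervals.

For $|\sigma|<\frac12$, replace $x$ by the coordinate
$$\eta=\bigl((1+\rho+2\sigma)u,\ (1+\rho-2\sigma)v\bigr).$$
For fixed $\sigma$, this is the gradient of the uniformly convex function $\frac12\rho+\frac14\rho^2-\sigma Q$. It is therefore a diffeomorphism of $\mathbb R^n$. Since $|\eta|\ge|x|^3$, the *box* $\{|\eta|\le2,\ |\sigma|\le0.48\}$ lies in the interior of the region above.

For a function $\ell=\ell(\rho)$, put
$$C(x)=\bigl((\rho+2Q)u,\ (\rho-2Q)v\bigr),\qquad P_\ell(x)=\ell x+C(x).$$
In the coordinates $(\eta,\sigma)$, the sheet is parametrized by $x\mapsto(P_1(x),Q(x))$.

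We have $P_\ell=(Au,Bv)$, with $A=\ell+\rho+2Q$ and $B=\ell+\rho-2Q$. Suppose $A,B>0$. Then $P_\ell$ preserves the directions of $u$ and $v$, and it acts on $\zeta=|u|+i|v|$ by
$$\zeta\longmapsto\ell(|\zeta|^2)\,\zeta-\bar\zeta^{\,3}.\tag{3}$$
Consequently
$$\det dP_\ell=A^{k-1}B^{l-1}\Bigl((\ell+\rho\ell')^2-|\ell'\zeta^2-3\bar\zeta^2|^2\Bigr).\tag{4}$$
This formula also holds when $k=0$ or $l=0$, because the derivative of (3) is diagonal along the axes.

For $\ell=1$ and $|Q|<\frac12$, the determinant has the sign of $1-9\rho^2$. At $x=0$ we have $\nu(\partial_\sigma)<0$, since the point is bad. Hence the coordinate field $\partial_\sigma$ of the system $(\eta,\sigma)$ satisfies $\nu(\partial_\sigma)>0$ exactly where $\rho>\frac13$.

All points outside the boxes are good, and the conditions on $X$ are convex. A partition of unity therefore gives a vector field $X$ on $S^n\times\mathbb R$ such that:

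- $ds(X)=1$, and $X=\partial_s$ outside a compact set;
- $X=\kappa^{-2}\partial_\sigma$ on each box;
- $\nu(X)>0$ on all sheets, outside the discs $\{\rho\le\frac13\}$.

Integrating $X$ gives a diffeomorphism $\Psi(q,s)=(\psi_s(q),s)$ with $\Psi_*\partial_s=X$ and $\psi_s=\mathrm{id}$ for $s\ll0$. The maps $(\psi_{s-\tau}(q),s)$, for $\tau\ge0$, join $\Psi$ to a map that is the identity near $g(M)$. So replacing $g$ by $\Psi^{-1}\circ g$ changes $e$ by an isotopy.

Now $p$ is an orientation-preserving local diffeomorphism outside the discs $\{\rho\le\frac13\}$. Each box has become a product,
$$(\eta,\sigma)\mapsto(\iota(\eta),\,s_0+\kappa^2\sigma),$$
where $\iota$ embeds the ball $\{|\eta|\le2\}$ in $S^n$.

### Step 4. The replacement disc

Fix one box. By the disc theorem, after an isotopy of $S^n$ and a choice of orthonormal coordinates on $\mathbb R^{n+1}$, we may assume that
$$\iota(\eta)=\frac{(2\eta,\ |\eta|^2-1)}{1+|\eta|^2}.$$
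We use this formula to identify all of $S^n$ with $\mathbb R^n\cup\{\infty\}$. By Step 3, a map $P$ from the $x$-disc in $M$ to $\mathbb R^n\subset S^n$ preserves orientation exactly where $\det dP<0$.

Put $c=0.4$. Choose a smooth convex function $\mu(\rho)$ equal to $\max(c,\rho)$ outside $(0.39,0.41)$, and set $\lambda=\mu/\rho$. Then
$$\lambda\ge1,\qquad\lambda'\le0,\qquad\lambda+\rho\lambda'=\mu'\ge0.$$
On $D=\{\rho\le0.44\}$ we shall replace $(P_1,Q)$ by $(P_\lambda,Q)$. The two maps agree for $\rho\ge0.41$. For $P_\lambda$ we have $A,B\ge1-\rho>0$. We examine $P_\lambda$ in three regions.

*The region $\rho\ge0.39$.* Here $\lambda\le\frac{40}{39}<3\rho$. Hence
$$|\lambda'\zeta^2-3\bar\zeta^2|\ \ge\ 3\rho+\rho\lambda'\ >\ \lambda+\rho\lambda'\ \ge\ 0,$$
and (4) is negative.

*The region $0<\rho\le0.39$.* Here (3) is the complex conjugate of the holomorphic function $c/\zeta-\zeta^3$. So (4) is negative except where $\zeta^4=-c/3$.

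There is exactly one such point in the closed first quadrant. It is a nondegenerate critical point, it lies on the diagonal, and it has $\rho=\sqrt{2/15}<0.39$. Thus $P_\lambda$ is simply ramified along a copy of $S^{k-1}\times S^{l-1}$, which it embeds. This set is empty if $kl=0$.

*The origin.* For any smooth vector-valued function $L$, the map $P=(c/\rho)(x+\rho L)$ satisfies
$$\frac{P}{|P|^2}=\frac{x+\rho L}{c\,\bigl(1+2\langle x,L\rangle+\rho|L|^2\bigr)}.\tag{5}$$
Taking $L=C/c$ shows that $P_\lambda$ extends over $0$ as a local diffeomorphism, with $P_\lambda(0)=\infty$.

So $P_\lambda\colon D\to S^n$ is simply ramified.

### Step 5. The replacement is an isotopy

No other part of $M$ maps into the $g$-image of the slightly larger disc $\{\rho\le0.45\}$, and $g$ embeds this disc. We may therefore change $z$ freely in its interior, through embeddings. Arrange, for a large constant $H$, that
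$$z=H-\rho\ \text{ on }D,\qquad z<H-0.44\ \text{ on }M\setminus D .$$

Call a smooth map $G\colon D\to\mathbb R^{n+1}$ *allowed* if it agrees with $g$ near $\partial D$, is an immersion at $0$, and embeds every sphere $\{\rho=\text{const}>0\}$. Replacing $g|_D$ by an allowed map, while keeping $z$, gives an embedding of $M$. It suffices to join $(P_1,Q)$ to $(P_\lambda,Q)$ through allowed maps.

Apply homotopies (i) and (ii) below for both $\ell=1$ and $\ell=\lambda$.

**(i)** Deform $C$ linearly to $\chi(\rho)C$, where $0\le\chi\le1$, $\chi=0$ for $\rho\le0.42$, and $\chi=1$ for $\rho\ge0.43$.

Away from $0$, every intermediate map has the form $(Au,Bv,Q)$, where $A$ and $B$ are positive smooth functions of $(\rho,Q)$. On a sphere of given radius, the last coordinate determines $A$ and $B$, and then $u$ and $v$ are recovered smoothly. So each sphere is embedded. Smoothness and the immersion condition at $0$ are clear for $\ell=1$, and follow from (5) for $\ell=\lambda$.

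**(ii)** On $\{\rho\le0.42\}$ the $S^n$-component is now $\ell x$. By itself it embeds each sphere and is an immersion at $0$. So we may deform $Q$, within this region, to a function that vanishes for $\rho\le0.41$. Use the same function for both values of $\ell$.

**(iii)** The two resulting maps agree for $\rho\ge0.41$. For $\rho\le0.41$, their first $n$ Euclidean coordinates in $\mathbb R^{n+1}$ are
$$\frac{2\exp(s_0)}{1+\rho}\,x\qquad\text{and}\qquad\frac{2\exp(s_0)\,\mu}{\rho+\mu^2}\,x .$$
Both have the form $b(\rho)x$ with $b$ smooth and positive, including at $\rho=0$. So the straight-line homotopy between the two maps in $\mathbb R^{n+1}$ consists of allowed maps. This is the step that crosses the axis.

### Step 6. Conclusion

The replacement leaves the function $s\circ g$ unchanged. Each remaining box therefore still meets only its own sheet, and we can treat the boxes one after another. At the end, $p$ is simply ramified along a disjoint union of submanifolds $\mathcal R_j$, each of which it embeds.

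By Step 4, $p$ maps a tubular neighbourhood $T_j$ of $\mathcal R_j$ onto a tubular neighbourhood $T_j'$ of $p(\mathcal R_j)$, as a double branched cover. As in [EF, §4], replace $p|_{T_j}$ by its composition with a small generic diffeomorphism supported in the interior of $T_j'$. Embeddings form an open set, so this changes $e$ by an isotopy. The images $p(\mathcal R_j)$ now have normal crossings. For $n\le3$ they are disjoint, and the braid is simple.

Finally let $n=3$. By [EF, Theorem 4.1], a simple braid becomes a contact submanifold once its suitably oriented branch link is isotoped to be positively transverse and the $\mathbb R^2$-coordinate is scaled down. Both operations preserve simple braids. ∎

## 5. Proof of Theorem C

A smooth hypersurface in $\mathbb C^3$ has trivial normal bundle, so its first Chern class vanishes. We prove the converse.

We pass freely between Stein and Weinstein deformation classes [CE]. Given homologically nontrivial simple closed curves $c_1,\dots,c_k$ on a surface $\Sigma$ with boundary, write $W(\Sigma;c_1,\dots,c_k)$ for the total space of the corresponding abstract Weinstein Lefschetz fibration. Its deformation class depends only on the oriented surface and the isotopy classes of the curves, and is unchanged by positive stabilization. We use two results of Giroux and Pardon.

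**(L1)** Every Stein domain of complex dimension two has this form, up to deformation [GP, Theorem 1.10]. In this dimension, the existence of Lefschetz fibrations goes back to Loi–Piergallini and Akbulut–Ozbagci.

**(L2)** Let $\pi$ be a holomorphic Lefschetz fibration over the closed unit disc, with fibre $\Sigma$ and vanishing cycles $c_i$. Suppose its horizontal boundary is the regular zero set of a strictly plurisubharmonic function $\psi\le0$. Then, for small $a>0$, the domain $\{(1-|\pi|^2)(-\psi)\ge a\}$ is deformation equivalent to $W(\Sigma;c_1,\dots,c_k)$ [GP, Definition 1.4 and §6.2].

### Admissible vanishing cycles

Present $W$ by (L1), and stabilize so that $\partial\Sigma$ is connected. For any framing of $\Sigma$, the class $c_1(W)$ is represented by the cochain that assigns to each 2-handle the winding number of its vanishing cycle [Go, Proposition 2.3], [EO, §3].

Since $c_1(W)=0$, these winding numbers are the values of a class in $H^1(\Sigma;\mathbb Z)$. Changing the framing by this class makes all $c_i$ admissible. By Lemma 2.1 we may assume that $\Sigma=F$ and that the $c_i$ are admissible for $\phi_F$.

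### The algebraic surface

We use a device of Rudolph [Ru1]. By (F3), $c_i$ is the vanishing cycle of $f$ along a path $\gamma_i$ from $0$ to $\Delta$, meeting $\Delta$ only at its end. Choose the $\gamma_i$ to be immersed, and to leave $0$ along distinct rays in the cyclic order of their indices.

These paths define a map of a planar star with $k$ legs. Thicken it to an orientation-preserving immersion $h$ of an open disc, so thin that $h^{-1}(\Delta)$ consists only of the ends of the legs.

Pull back the complex structure, uniformize, and shrink the disc slightly. Then $h$ is holomorphic near the closed unit disc, whose interior contains the star. Approximate $h$ by a polynomial with no critical value in $\Delta$, and call the polynomial $h$ again.

The surface
$$V=\{(t,x,y)\in\mathbb C^3: f(x,y)=h(t)\}$$
is smooth. Over $|t|\le1$, the function $t$ is a Lefschetz fibration on $V$ with vanishing cycles $c_1,\dots,c_k$.

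### Cutting by a ball

Put $\varrho=|t|^2+|x|^2+|y|^2$. On the fibres over $|t|\le1$ we have, uniformly as $|x|\to\infty$,
$$\frac xy\,\frac{dy}{dx}=-\frac{mx^m-mx}{3y^3-3y}\longrightarrow\frac m3 .$$
So far out, increasing $|x|$ radially also increases $|y|$. Hence there is $R_0$ such that, in $\{\varrho\ge R_0\}$, these fibres are smooth and $\varrho$ has no critical points on them.

On the compact set $V\cap\{|t|=1,\ \varrho\le R_0\}$ we have $d|t|^2\ne0$. So there is $\kappa>0$ such that, on $V$,
$$d|t|^2+b\,d\varrho\ne0\quad\text{whenever }\ \varrho\le R_0,\ \ 1-\kappa\le|t|^2\le1,\ \ 0\le b\le\kappa.\tag{6}$$

For $R>R_0$, $0<a\le1$ and $\tau\in[0,1]$, put
$$G_\tau(\varrho)=(1-\tau)\frac{2\varrho}{R}+\tau\frac{a}{R-\varrho},\qquad W_\tau=V\cap\{\varrho<R,\ |t|^2+G_\tau(\varrho)\le1\}.$$
Fix $R$ so large that $G_\tau,G_\tau'\le\kappa$ on $[0,R_0]$ for all such $a$ and $\tau$. Then fix $a$ small enough for (L2), applied with $\pi=t$ and $\psi=\varrho-R$. Thus $W_1$ is deformation equivalent to $W$.

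Since $G_\tau'>0$ and $G_\tau''\ge0$, the defining functions of the $W_\tau$ are strictly plurisubharmonic. The $W_\tau$ all lie in one compact subset of $\{\varrho<R\}$.

Their boundaries are regular level sets. At a boundary point with $\varrho\ge R_0$, the defining function has nonzero derivative along the fibre. At a boundary point with $\varrho\le R_0$, statement (6) applies. So $W_\tau$ is a deformation of Stein domains.

Finally, $W_0$ is the intersection of $V$ with the ellipsoid $\{|t|^2+2\varrho/R\le1\}$, whose boundary is transverse to $V$. A complex linear change of coordinates carries this ellipsoid to the unit ball. ∎
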